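\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bb#1{\mathbb{#1}}
\def\geq{\geqslant}
\def\leq{\leqslant}
\newcommand\ee{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Local limit theorem at the entropy scale]{Local limit theorem at the entropy scale for the operator norm of products of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
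We determine how short the intervals in the local limit theorem for $\log\|g_n\cdots g_1\|$ can be, when the $g_i$ are drawn independently from a finite family of matrices in ${\rm SL}_d(\bb R)$ according to a law of entropy $H$. For almost every family whose first Lyapunov gap is less than $2H$, the theorem holds in most intervals of length $e^{-sn}$ if $s<H$, and fails in most of them if $s>H$. No uniform hyperbolicity, discreteness or Diophantine condition is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Notation and background}

Fix integers $d,k\geq 2$ and a probability vector $(p_1,\ldots,p_k)$ with positive entries, and let
\[
H=-\sum_{i=1}^k p_i\log p_i
\]
be its entropy. We equip $\Theta={\rm SL}_d(\bb R)^k$ with Haar measure. Given $\theta=(A_1,\ldots,A_k)\in\Theta$, let $g_1,g_2,\ldots$ be independent random matrices with law $\sum_i p_i\delta_{A_i}$, and let $\lambda_1\geq\lambda_2$ be their first two Lyapunov exponents. The symbol $\|\cdot\|$ stands for the Euclidean operator norm.

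The tuples which generate a Zariski dense subgroup form an open subset $\Theta^*\subset\Theta$ of full measure. For $\theta\in\Theta^*$, one has $\lambda_1>\lambda_2$, and there is $\upsilon>0$ such that, for all $a<b$,
\begin{align}\label{classical}
\upsilon\sqrt{2\pi n}\;\bb P\big(\log\|g_n\cdots g_1\|-n\lambda_1\in[a,b]\big)\xrightarrow[n\to\infty]{}b-a.
\end{align}
This local limit theorem goes back to Le Page \cite{LP}; see also \cite{Gui,BQ}. Grama, Quint and Xiao \cite{GQX} have recently extended it to arbitrary norms and to strongly irreducible semigroups without proximal elements.

We ask down to which scale \eqref{classical} remains true. For $\delta>0$ and $x\in\bb R$, set
\[
F_{n,\delta}(x)=\frac1\delta\,\bb P\big(\log\|g_n\cdots g_1\|-n\lambda_1\in[x,x+\delta]\big),
\qquad
G_n(x)=\frac{e^{-x^2/(2n\upsilon^2)}}{\upsilon\sqrt{2\pi n}}.
\]
Almost all of the law of $g_n\cdots g_1$ is carried by $e^{Hn+o(n)}$ matrices. Hence $F_{n,\delta}$ cannot resemble $G_n$ when $\delta$ is exponentially smaller than $e^{-Hn}$. Our result says that, for typical tuples whose Lyapunov gap is not too large, this is the only obstruction.

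\begin{theorem}\label{Main}
For almost every $\theta\in\Theta$ such that
\begin{align}\label{gap}
\lambda_1-\lambda_2<2H,
\end{align}
the following holds. For any $s\in(0,H)$, any sequence $(\delta_n)$ with $e^{-sn}\leq\delta_n\leq1$ and any real numbers $a<b$, we have
\begin{align}
&\int_a^b\Big|\upsilon\sqrt{2\pi n}\,F_{n,\delta_n}(x)-1\Big|\,dx\xrightarrow[n\to\infty]{}0,\label{local}\\
&\int_{\bb R}\big|F_{n,\delta_n}(x)-G_n(x)\big|\,dx\xrightarrow[n\to\infty]{}0.\label{global}
\end{align}
On the other hand, for every $\theta\in\Theta^*$, if $s>H$ and $\delta_n\leq e^{-sn}$, then $\sqrt n\,F_{n,\delta_n}$ tends to $0$ in Lebesgue measure on $\bb R$.
\end{theorem}

The Lyapunov exponents add up to zero, so $\lambda_1-\lambda_2\leq2\lambda_1\leq2\sum_ip_i\log\|A_i\|$. This gives an explicit special case.

\begin{corollary}
Take $p_1=\cdots=p_k=1/k$. For almost every $k$-tuple of matrices in ${\rm SL}_d(\bb R)$ of norm less than $k$, and for every $\ee\in(0,1)$, the convergences \eqref{local} and \eqref{global} hold with $\delta_n=k^{-(1-\ee)n}$.
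\end{corollary}

In other words, the logarithms of the norms of the $k^n$ products of length $n$ follow the Gaussian density down to their mean spacing, up to a factor $k^{\ee n}$.

\begin{remark}
The closest earlier result is the uniform spectral gap of Li \cite{Li}. It applies to every $\theta\in\Theta^*$ and reaches the scale $e^{-sn}$ for some small, unspecified $s>0$; Lemma \ref{Lem-coarse} below is a statement of this kind. Petkov and Stoyanov \cite{PS} have a similar result for periodic orbits. The exponents obtained in this way come from Dolgopyat's method or from sum-product estimates, and are not known to be sharp. For finite Bernoulli convolutions, the scale of the mean spacing was studied for almost every parameter by Benjamini and Solomyak \cite{BS}. We are not aware of an earlier determination of the critical scale for products of random matrices.
\end{remark}

\begin{remark}
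Some tuples must be excluded. If two distinct words of the same length $\ell$ have the same product, for instance if $A_1$ and $A_2$ commute, then $g_\ell\cdots g_1$ has entropy $\ell H'$ with $H'<H$. Applied to blocks of length $\ell$, the proof of the last assertion of Theorem \ref{Main} shows that \eqref{local} fails for $\delta_n=e^{-sn}$ as soon as $s>H'$.
\end{remark}

\begin{remark}
We do not know whether \eqref{gap} can be removed; the place where it enters is explained below. Also, our proof uses the analyticity of the Euclidean norm and the simplicity of $\lambda_1$. Thus it does not cover the arbitrary norms and the non-proximal semigroups for which \cite{GQX} treats fixed intervals.
\end{remark}

\subsection{Sketch of the proof}

For a word $w$ of length $n$, we regard $S_w(\theta)=\log\|w(\theta)\|$ as a function of the tuple. On a ball of radius $e^{-\ee n}$, a typical such function is very close to a polynomial of bounded degree. The proof has two main steps. We first show that these polynomials are well spread: the probability that they lie in a given ball of radius $\delta$ is at most $\delta^{1+\alpha}$, for some $\alpha>0$. We then deduce that their values at most points have no oscillation at scale $\delta$.

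The first step is a form of transversality, as in the work of Solomyak \cite{Sol} and, with derivatives of higher order, of Hochman \cite{Hoc} and Solomyak and Takahashi \cite{ST}. In those uniformly contracting settings, the limit point of an infinite word is an analytic function of the parameter. Here it is only a measurable function, and this is the main difficulty. After some preliminaries in Section \ref{Sec-prelim}, we prove in Section \ref{Sec-UC} that these measurable functions still have a strong unique continuation property: two typical ones with different first letters agree only to bounded order. The tools are plurisubharmonic functions, whose use for holomorphic families of random products is familiar from \cite{DD}.

In Section \ref{Sec-sep} we apply this to finite words. The derivatives of $S_w$ along simultaneous conjugations of the tuple determine the first left and right singular vectors of $w(\theta)$. If they are known with precision $e^{-L}$, these two vectors reveal about $L/(\lambda_1-\lambda_2)$ letters at each end of $w$. These letters carry the entropy $2HL/(\lambda_1-\lambda_2)$, which exceeds $L$ exactly when \eqref{gap} holds.

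The second step is carried out in Section \ref{Sec-smooth} by means of the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}. It is a variant of known restricted projection and local smoothing estimates, see \cite{GGW,CGY,Zahl}, and we claim no novelty for its method. In Section \ref{Sec-proof} we combine the two steps and use Li's theorem for the larger scales.

\section{Products depending on complex parameters}\label{Sec-prelim}

\subsection{The parameter space}

Let $\Theta_{\bb C}={\rm SL}_d(\bb C)^k$, a connected complex manifold of dimension $q=k(d^2-1)$. For a word $w=w_1\cdots w_n$ in the alphabet $\{1,\ldots,k\}$ and $z\in\Theta_{\bb C}$, we write $|w|=n$ and $w(z)=z_{w_1}\cdots z_{w_n}$. We denote by $\bb P$ the product measure with weights $p_i$, both on words of a given length and on $\Omega=\{1,\ldots,k\}^{\bb Z}$. Thus $w(\theta)$ has the law of $g_n\cdots g_1$. The shift is $(T\omega)_i=\omega_{i+1}$.

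Vectors and linear forms carry their standard Hermitian norms $|\cdot|$, and $\dist(x,y)=|x\wedge y|/(|x||y|)$ is the distance between the lines they span. Transposition, without complex conjugation, is denoted by $^\top$. The letters $c,C$ denote positive constants which may change from line to line.

Let $U$ be the set of $z\in\Theta_{\bb C}$ which generate a Zariski dense subgroup of the complex group ${\rm SL}_d(\bb C)$, and for which some $w(z)$ has $d$ eigenvalues with distinct moduli.

\begin{lemma}\label{Lem-U}
The set $U$ is open, dense and connected, and it contains $\Theta^*$.
\end{lemma}

\begin{proof}
A subgroup is Zariski dense if and only if it is infinite and acts irreducibly on $\mathfrak{sl}_d(\bb C)$. By Jordan's theorem, the finite subgroups satisfy a common law $[x^N,y^N]=1$, which no Zariski dense subgroup satisfies. Hence the Zariski dense tuples form a non-empty Zariski open set $V$. In particular, $U$ is open.

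A subsemigroup which is Zariski dense in ${\rm SL}_d(\bb R)$, or in ${\rm SL}_d(\bb C)$ viewed as a real group, contains an element whose eigenvalues have distinct moduli \cite[Chapter 6]{BQ}. So $\Theta^*\subset U$. If $z\in V\setminus U$, then the Lie algebra of the real Zariski closure of the group generated by $z$ is a proper real subalgebra which spans $\mathfrak{sl}_d(\bb C)$ over $\bb C$. It is therefore a real form, and $\tr\Ad(z_1)$ and $\tr\Ad(z_2)$ are both real. Thus the complement of $U$ is contained in a real algebraic set of codimension at least $2$.
\end{proof}

\subsection{Classical estimates}

Let $e=e_1\in\bb C^d$ and $\varphi=e_1^*\wedge e_2^*\in(\wedge^2\bb C^d)^*$. For $\omega\in\Omega$, define the holomorphic maps
\[
y_n^\omega(z)=(\omega_1\cdots\omega_n)(z)\,e,\qquad
f_n^\omega(z)=\varphi\circ\wedge^2(\omega_{-n+1}\cdots\omega_0)(z).
\]
For $z\in U$, the actions on $\bb C^d$ and on $(\wedge^2\bb C^d)^*$ are strongly irreducible and proximal. We shall use the following known facts.

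\smallskip
(P1) The functions $\lambda_1>\lambda_2$ are continuous on $U$ \cite{FK}. For $z\in U$, almost surely, $\frac1n\log|y_n(z)|\to\lambda_1(z)$ and $\frac1n\log|f_n(z)|\to\lambda_1(z)+\lambda_2(z)$ \cite[Chapter 4]{BQ}.

\smallskip
(P2) Every point of $U$ has a neighborhood on which, uniformly,
\[
\bb E\dist(y_n,y_{n+1})+\bb E\dist(f_n,f_{n+1})\leq Ce^{-cn}.
\]
This follows from Le Page's contraction inequality \cite[Lemma 13.5]{BQ}: for some $\gamma>0$ and some length of $w$, the supremum over distinct lines $x,y$ of $\bb E\big(\dist(w(z)x,w(z)y)/\dist(x,y)\big)^\gamma$ is less than $1$. This supremum is continuous in $z$.

\smallskip
In the next three statements, $\theta\in\Theta^*$ is fixed, $w$ is a random word of length $n$, and the constants do not depend on the unit vectors $x,x'\in\bb R^d$.

\smallskip
(P3) For $R\geq0$, we have $\bb P(|\log|w(\theta)x|-n\lambda_1|\geq R)\leq Ce^{-cR^2/n}$. The same holds for $\log\|w(\theta)\|$ and, with $\lambda_1+\lambda_2$ in place of $\lambda_1$, for $\log|\varphi\circ\wedge^2w(\theta)|$ and $\log\|\wedge^2w(\theta)\|$. This is Chernoff's bound, the Laplace transform near $0$ being controlled by perturbation theory \cite{LP}, \cite[Chapter 11]{BQ}.

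\smallskip
(P4) For $\rho>0$, we have $\bb P(|\langle x',w(\theta)e\rangle|\leq\rho|w(\theta)e|)\leq C(\rho^c+e^{-cn})$. This follows from (P2) and Guivarc'h's theorem on the H\"older regularity of the stationary measure \cite[Chapter 14]{BQ}.

\smallskip
(P5) The variable $(\log\|w(\theta)\|-n\lambda_1)/\sqrt n$ converges in law to $\mathcal N(0,\upsilon^2)$. Moreover, for all $t\in\bb R$,
\[
\big|\bb E\,e^{it\log|w(\theta)x|}\big|\leq C(1+|t|)^Ce^{-cn\min\{t^2,1\}}.
\]
For bounded $t$, this is the estimate on which \eqref{classical} rests \cite{LP,BQ}. For large $|t|$, it follows from Li's bound $\|P_{it}^n\|\leq C|t|^Ce^{-cn}$ for the transfer operator on H\"older functions, which is the quantitative form of his spectral gap theorem \cite[Section 4]{Li}.

\section{Unique continuation for limit directions}\label{Sec-UC}

\subsection{Non-vanishing}

By (P1), (P2), Fubini's theorem and the Borel--Cantelli lemma, there is a Borel set $\Omega_0\subset\Omega$ of full measure with the following property. For $\omega\in\Omega_0$ and almost every $z\in U$, the limits in (P1) hold, and the lines spanned by $y_n^\omega(z)$ and $f^\omega_n(z)$ converge to lines $\xi^\omega(z)$ and $\zeta^\omega(z)$ at speed $O(e^{-cn})$. Locally in $z$, the exponent $c$ can be chosen independent of $z$ and $\omega$.

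We call a pair $(\omega,\omega')$ \emph{admissible} if $\omega_i=\omega'_i$ for all $i\leq0$ and $\omega_1\neq\omega_1'$. For such a pair, set
\[
R_n=f_n^\omega(y_n^\omega\wedge y_n^{\omega'}),\qquad
N_n=|f_n^\omega|\,|y_n^\omega|\,|y_n^{\omega'}|,\qquad
h_n=\frac{|R_n|}{N_n}\in[0,1].
\]
The function $R_n$ is holomorphic and $\log N_n$ is plurisubharmonic. The ratio $h_n$ depends only on the three lines involved, and is $2$-Lipschitz in each of them. We write $h$ for its limit, wherever the three lines converge.

\begin{lemma}\label{Lem-nonvanishing}
For any admissible pair of elements of $\Omega_0$, we have $h>0$ almost everywhere on $U$.
\end{lemma}

\begin{proof}
Let $Z=\{h=0\}$, $\Lambda=3\lambda_1+\lambda_2$ and $u=\limsup\frac1n\log|R_n|$. The functions $\frac1n\log|R_n|$ are locally uniformly bounded above, so, by Fatou's lemma, $u$ satisfies the sub-mean value inequality on coordinate balls. Near a given point of $U$ we have, almost everywhere,
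\[
u=\Lambda\ \text{ outside }Z,\qquad u\leq\Lambda-c\ \text{ on }Z.
\]
Choose a coordinate ball $B$ around this point on which the oscillation of $\Lambda$ is less than $2^{-2q-1}c$. Then, for almost every $z\in B\setminus Z$, the set $Z$ has relative measure less than $2^{-2q-1}$ in every ball centered at $z$ and contained in $B$.

Suppose that $Z$ and its complement both meet $\frac14B$ in positive measure. By moving a small ball from a density point of one set to a density point of the other, we find a ball $B'\subset\frac14B$ in which $Z$ has relative measure $\frac12$. Take a typical $z\in B'\setminus Z$. The ball centered at $z$ with twice the radius of $B'$ contains $B'$, so $Z$ has relative measure at least $2^{-2q-1}$ in it. This is a contradiction. Since $U$ is connected, $Z$ is either null or conull in $U$.

It remains to find an open set on which $h>0$. Let $D\in{\rm SL}_d(\bb R)$ be diagonal with positive, strictly decreasing entries, and consider $z_i=b_iD^Nb_i^{-1}$, where $b_i\in{\rm SL}_d(\bb C)$. As $N\to\infty$, after normalization, $z_i$ tends to a rank one projection onto $x_i=b_ie$, and $f\mapsto f\circ\wedge^2z_i$ tends to a rank one projection onto $\varphi_i=\varphi\circ\wedge^2b_i^{-1}$. For generic $(b_i)$, these projections kill none of $e,x_j,\varphi,\varphi_j$, and $\varphi_l(x_i\wedge x_j)\neq0$ for all $l$ and all $i\neq j$. Take $N$ large. For every tuple close to $(z_i)$, induction on $n\geq1$ shows that the lines of $y_n^\omega$ and $f_n^\omega$ stay close to those of $x_{\omega_1}$ and $\varphi_{\omega_0}$, for all $\omega$. So the $h_n$ are bounded below on an open set, which meets $U$ by Lemma \ref{Lem-U}.
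\end{proof}

\subsection{A three balls inequality}

We now fix $\theta\in\Theta^*$ and holomorphic coordinates near $\theta$. We denote by $B(\theta,\rho)$ the complex ball of radius $\rho$, and we abbreviate $B_t=B(\theta,e^{-t})$. Let $t_0$ be a large constant, such that (P2) holds on $B=B_{\sqrt{t_0}}$.

Given $c_0\in(0,1]$ and $C_0>0$, let $\mathscr E_n$ be the set of $\omega$ such that:
\begin{itemize}
\item[(a)] $\vol\{z\in B:\dist(y_n,y_{n+1})+\dist(f_n,f_{n+1})>e^{-2c_0n}\}\leq e^{-2c_0n}$;
\item[(b)] for all $t\in[t_0,n]$, we have $\sup_{B_{\sqrt t}}\log|y_n|\leq\log|y_n(\theta)|+C_0nt^{-1/5}$, and the same inequality holds for $f_n$.
\end{itemize}
This event depends only on the coordinates with indices in $[-n,n+1]$.

\begin{lemma}\label{Lem-events}
The constants can be chosen so that $\bb P(\mathscr E_n^c)=O(n^{-10})$.
\end{lemma}

\begin{proof}
For (a), integrate (P2) over $B$ and apply Markov's inequality twice.

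For (b), note that $\|x(\theta)\|\geq1$ for every word $x$. Hence there is $C'\geq1$ such that $\|x(z)\|\leq2\|x(\theta)\|$ whenever $|x|=m$ and $z\in B_{C'm}$. Take $m=\lfloor\sqrt t/C'\rfloor$, so that $1\leq m\leq\sqrt n$. Cutting $\omega_1\cdots\omega_n$ into blocks $x_i$ of length $m$ and a remainder, we get
\[
\sup_{B_{\sqrt t}}\log|y_n|\leq\sum_{i\leq n/m}\log\big(2\|x_i(\theta)\|\big)+Cm.
\]
The terms of the sum are independent and bounded by $Cm$, and by (P3) their mean is at most $m\lambda_1+C\sqrt m$. By Hoeffding's inequality, the sum is at most $n\lambda_1+Cn/\sqrt m+n^{4/5}$ outside an event of probability $\exp(-cn^{1/10})$. We take the union over $m\leq\sqrt n$. By (P3), we may also assume that $\log|y_n(\theta)|\geq n\lambda_1-n^{4/5}$. Since $n^{4/5}\leq nt^{-1/5}$, this gives (b) for $y_n$. The same argument applies to $f_n$.
\end{proof}

Let $K(n_0)=\bigcap_{n\geq n_0}\mathscr E_n$, a compact set. If $n_0$ is large and $\omega\in K(n_0)$, then by (a) the limits $\xi^\omega$ and $\zeta^\omega$ exist almost everywhere on $B$, and
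\begin{align}\label{approx}
\vol\big\{z\in B:\dist(y_n^\omega,\xi^\omega)+\dist(f_n^\omega,\zeta^\omega)>e^{-c_0n}\big\}\leq e^{-c_0n},\qquad n\geq n_0.
\end{align}
For an admissible pair in $K(n_0)$, we denote by $\mathcal P(t,M)$ the assertion that $h\leq e^{-M}$ on at least half of $B_t$, in volume. The next lemma says that the apparent order of vanishing $M/t$ is almost preserved when the radius is replaced by its square root.

\begin{lemma}\label{Lem-three}
There are constants $C_1,t_1\geq1$ and, for each large $n_0$, a constant $\kappa_0\geq1$, such that for any admissible pair in $K(n_0)$, any $t\geq t_1$ and any $M\geq\kappa_0t$,
\[
\mathcal P(t,M)\ \Longrightarrow\ \mathcal P\Big(\frac t2,\big(1-C_1t^{-1/5}\big)\frac M2\Big).
\]
\end{lemma}

\begin{proof}
Let $n=\lceil M/c_0\rceil$. If $\kappa_0$ is large, then $n\geq\max\{t,n_0\}$ and $2e^{-M}\leq\frac16\vol(B_t)$. By \eqref{approx},
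\begin{align}\label{hhn}
|h-h_n|\leq4e^{-M}\quad\text{on $B$, outside a set of volume }\tfrac16\vol(B_t).
\end{align}
If $R_n$ vanishes identically, we are done. Otherwise, let $N^*$ be the supremum of $N_n$ on $B_{\sqrt t}$. By (b),
\begin{align}\label{Nstar}
\log N^*\leq\log N_n(\theta)+\Delta,\qquad\text{where }\Delta=CMt^{-1/5}.
\end{align}
The plurisubharmonic function $u=\log(|R_n|/N^*)$ is non-positive on $B_{\sqrt t}$. By \eqref{hhn}, it is at most $2-M$ on a third of $B_t$. The function $m(\tau)=\sup_{B_\tau}u$ is non-increasing, and it is convex by Hadamard's three circles theorem. Hence
\begin{align}\label{convex}
m(\tau)\leq\frac{\tau-\sqrt t}{t-\sqrt t}\,m(t),\qquad\sqrt t\leq\tau\leq t.
\end{align}
In particular, $m(t-2)-m(t)\leq C|m(t)|/t$.

Choose a point of $\overline{B_t}$ where $u=m(t)$. The ball of radius $2e^{-t}$ around this point lies between $B_t$ and $B_{t-2}$. By the sub-mean value inequality on this ball, the average over $B_t$ of the non-negative function $m(t-2)-u$ is at most $4^q(m(t-2)-m(t))$. Restricting to the third of $B_t$ found above, we obtain
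\[
m(t)\leq m(t-2)\leq2-M+C|m(t)|/t.
\]
So $m(t)\leq-(1-C/t)M$, and \eqref{convex} gives $m(t/2)\leq-(1-Ct^{-1/2})M/2$.

Finally, by \eqref{Nstar} and the sub-mean value inequality at $\theta$, the non-negative function $\log(N^*/N_n)$ has average at most $\Delta$ over $B_{t/2}$. Therefore $h_n\leq\exp(m(t/2)+4\Delta)$ on three quarters of $B_{t/2}$. We conclude by using \eqref{hhn} again.
\end{proof}

\subsection{Bounded order of vanishing}

\begin{proposition}\label{Prop-order}
Let $\theta\in\Theta^*$ and $\beta>0$. There exist a large $n_0$, a compact set $K\subset K(n_0)$ and constants $\kappa,t_2$ such that:
\begin{enumerate}
\item for any admissible pair in $K$ and any $t\geq t_2$, we have $h>e^{-\kappa t}$ on more than half of $B_t$;
\item $\bb P\big(\#\{0\leq j<n:T^j\omega\notin K\}>\beta n\big)=O(1/n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $t_2\geq t_1$ with $\sum_{i\geq1}C_1(2^it_2)^{-1/5}\leq\frac12$. By Lemma \ref{Lem-events}, we can choose $n_0$ and a compact set $K'\subset K(n_0)\cap\Omega_0$ with $\bb P(K')>1-\beta/2$. Let $K_m$ be the set of elements of $K(n_0)$ which agree with some element of $K'$ on $[-m,m]$.

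We claim that, for some $m$, all admissible pairs in $K_m$ satisfy
\begin{align}\label{start}
\vol\{z\in B:h(z)\leq e^{-m}\}<\tfrac12\vol(B_{2t_2}).
\end{align}
If not, choose a counterexample for each $m$. A subsequence of these pairs converges to an admissible pair in $K'$. As $h_n$ depends on finitely many letters, \eqref{approx} shows that the associated functions $h$ converge in measure on $B$ to the function $h$ of the limit pair. The latter then vanishes on a set of positive measure, which contradicts Lemma \ref{Lem-nonvanishing}.

Take $K=K_m$ and $\kappa=2\max\{\kappa_0,m\}$. Suppose that $\mathcal P(t,\kappa t)$ holds for some $t\geq t_2$. Apply Lemma \ref{Lem-three} until the first argument lies in $[t_2,2t_2)$. By the choice of $t_2$, the ratio $M/t$ stays at least $\kappa/2$ along the way. We obtain $\mathcal P(t',\kappa t'/2)$ for some $t'\in[t_2,2t_2)$, contradicting \eqref{start}. This proves (1).

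By Lemma \ref{Lem-events}, for large $N$, the set $K$ differs by a set of measure $O(N^{-9})$ from an event depending only on the coordinates in $[-N,N+1]$. So the covariances of the stationary sequence $\mathbf 1_K\circ T^j$ are summable. Since $\bb P(K^c)<\beta/2$, assertion (2) follows from Chebyshev's inequality.
\end{proof}

\section{Separation of the norm functions}\label{Sec-sep}

We keep $\theta\in\Theta^*$ fixed, and we use holomorphic coordinates in which $\Theta$ corresponds to the real points. We write $\chi=\lambda_1-\lambda_2$, the exponents being those of $\theta$. Recall that $S_w=\log\|w(\cdot)\|$ on $\Theta$. This section is devoted to the following estimate.

\begin{proposition}\label{Prop-sep}
Let $\theta\in\Theta^*$ and $\eta>0$. For any small enough $\ee>0$, there are sets $W_n$ of words of length $n$ with $\bb P(W_n^c)=O(1/n)$ such that, for large $n$, for $r=e^{-\ee n}$ and for every $w\in W_n$:
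\begin{enumerate}
\item $S_w$ extends holomorphically to $B(\theta,\sqrt r)$, where $|S_w-n\lambda_1|\leq n$;
\item for every $\rho>0$,
\[
\bb P\Big(w'\in W_n:\sup_{B(\theta,r)}|S_{w'}-S_w|\leq\rho\Big)\leq e^{\eta n}\max\big\{\rho^{2H/\chi},e^{-Hn}\big\}.
\]
\end{enumerate}
\end{proposition}

\subsection{Regular words and singular vectors}

We say that a word $w$ of length $n$ is \emph{regular} if every subword $x$ of consecutive letters satisfies, with errors at most $n^{3/4}$,
\begin{equation}\label{regular}
\begin{gathered}
\log\|x(\theta)\|\approx|x|\lambda_1,\qquad\log|x(\theta)e|\approx|x|\lambda_1,\qquad\log\bb P(x)\approx-|x|H,\\
\log\|\wedge^2x(\theta)\|\approx|x|(\lambda_1+\lambda_2),\qquad\log|\varphi\circ\wedge^2x(\theta)|\approx|x|(\lambda_1+\lambda_2),
\end{gathered}
\end{equation}
and if the same holds for $x(\theta)^\top$. The transposed tuple belongs to $\Theta^*$ and has the same Lyapunov exponents. So, by (P3) and Hoeffding's inequality, $w$ is regular with probability $1-O(n^{-10})$.

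Let $w$ be regular, let $\ee>0$ be fixed and let $z\in B(\theta,\sqrt r)$. Writing $z_i=A_i+O(\sqrt r)$ and expanding the product, we get, for every subword $x$ and large $n$,
\[
\|x(z)-x(\theta)\|\leq e^{|x|\lambda_1+n^{3/4}}\sum_{l\geq1}\big(Cn\sqrt r\,e^{n^{3/4}}\big)^l\leq e^{|x|\lambda_1-\ee n/3}.
\]
There is a similar bound for $\wedge^2x$. Therefore the matrix estimates in \eqref{regular} hold throughout $B(\theta,\sqrt r)$, with errors $o(n)$.

The ratio of the second singular value of $w(\theta)$ to the first is $e^{-\chi n+o(n)}$. Hence the complex symmetric matrix $w(z)w(z)^\top/\|w(\theta)\|^2$ is exponentially close to a fixed real orthogonal projection of rank one. Its eigenvalue near $1$ is simple and depends holomorphically on $z$. This yields a holomorphic extension of $S_w$ with $|S_w-n\lambda_1|=o(n)$, together with holomorphic vectors $u=u_w$ and $v=v_w$ such that
\[
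w\,v=e^{S_w}u,\qquad w^\top u=e^{S_w}v,\qquad u^\top u=v^\top v=1.
\]
On $B(\theta,\sqrt r)$, the vectors $u$ and $v$ are exponentially close to the real unit vectors $u(\theta)$ and $v(\theta)$.

Split $w=w^-w^+$ into two subwords and put $v^+=w^+v$, so that $u=e^{-S_w}w^-v^+$. The upper bounds on $\|w^-\|$ and $\|w^+\|$ force $|v^+|=e^{|w^+|\lambda_1+o(n)}$. From the inequality $|Ax\wedge Ay|\leq\|\wedge^2A\||x||y|$, we deduce that, on $B(\theta,\sqrt r)$,
\begin{align}\label{ends}
\dist(u,w^-e)\leq e^{-\chi|w^-|+o(n)},\qquad\dist(v^+,w^+e)\leq e^{-\chi|w^+|+o(n)}.
\end{align}
By transposition, we also have $\dist(v,(w^+)^\top e)\leq e^{-\chi|w^+|+o(n)}$.

Take for $w^\pm$ the two halves of $w$ and condition on $w^+$. We apply (P4) to $w^-$ with $\rho=e^{-\sqrt n/4}$, once with $x'$ parallel to $w^+(\theta)^\top e$ and once with $x'$ orthogonal to it. We find that, for regular words outside a set of probability $O(n^{-10})$,
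\begin{align}\label{angle}
\big|(u^\top v)\big(1-(u^\top v)^2\big)\big|\geq e^{-\sqrt n}\quad\text{on }B(\theta,\sqrt r).
\end{align}

\subsection{Derivatives along conjugations}

For $X\in\mathfrak{sl}_d(\bb C)$, let $D_X$ be the holomorphic vector field which generates the flow $z\mapsto(e^{tX}z_ie^{-tX})_i$. Since $D_Xw=Xw-wX$, first order perturbation of the eigenvalue gives
\begin{align}\label{gradient}
D_XS_w=e^{-S_w}u^\top(Xw-wX)v=\tr\big(X(uu^\top-vv^\top)\big).
\end{align}
The matrix $uu^\top-vv^\top$ has trace zero, so these derivatives determine it. In turn, it determines $u$ and $v$ locally.

\begin{lemma}\label{Lem-linear}
Let $u,v,u',v'\in\bb C^d$ have norm at most $2$, each of them satisfying $x^\top x=1$. Set
\[
\gamma=u^\top v,\qquad\rho=|u-u'|+|v-v'|,\qquad E=(u'u'^\top-v'v'^\top)-(uu^\top-vv^\top).
\]
Then $|\gamma(1-\gamma^2)|\,\rho\leq C(\|E\|+\rho^2)$.
\end{lemma}

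\begin{proof}
Let $\dot u=u'-u$ and $\dot v=v'-v$. Up to errors $O(\rho^2)$, we have $u^\top\dot u=v^\top\dot v=0$ and
\[
Eu=\dot u-\gamma\dot v-(u^\top\dot v)v,\qquad Ev=\gamma\dot u-\dot v+(v^\top\dot u)u.
\]
With the same errors, $u^\top Eu=-2\gamma\,u^\top\dot v$ and $v^\top Ev=2\gamma\,v^\top\dot u$. Consequently $\gamma(\dot u-\gamma\dot v)$ and $\gamma(\gamma\dot u-\dot v)$ are $O(\|E\|+\rho^2)$. It remains to solve for $\dot u$ and $\dot v$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop-sep}}

Let $\beta>0$ be small, and let $K$ and $\kappa$ be given by Proposition \ref{Prop-order}. For each $n$, by Fubini's theorem, we can fix the letters $\omega_i$, $i\notin[1,n]$, so that the following holds with probability $1-O(1/n)$: the sequence $\omega$ obtained by inserting $w$ in positions $1,\ldots,n$ satisfies
\[
\#J(w)\leq\beta n,\qquad\text{where }J(w)=\{0\leq j<n:T^j\omega\notin K\}.
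\]
We make the same construction for the reversed word and the transposed tuple, and we use constants $\kappa$ and $c_0$ which work for both. Let $W_n$ be the set of regular words which satisfy \eqref{angle} and these two conditions. Then $\bb P(W_n^c)=O(1/n)$, and (1) has already been proved.

The \emph{label} of $w\in W_n$ consists of its first and last $\lceil\beta n\rceil$ letters, the set $J(w)$, the letters $w_{j+1}$ for $j\in J(w)$, and the analogous data for the reversed word. There are at most $e^{\beta'n}$ labels, where $\beta'\to0$ as $\beta\to0$. We fix $\beta$, and then $\ee$, so that
\begin{align}\label{choice}
\beta'+2H\beta/\chi<\eta,\qquad(\kappa+2q+2)\,\ee<\beta\min\{c_0,\chi\}.
\end{align}

We claim that, if two distinct words $w,w'\in W_n$ have the same label and their longest common prefix has length $j$, then
\begin{align}\label{separation}
\sup_{B(\theta,r)}|S_w-S_{w'}|\geq e^{-\chi j-\beta n}.
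\end{align}
Primes will refer to $w'$. As the labels agree, we have $j\geq\beta n$, $n-j\geq\beta n$ and $j\notin J(w)=J(w')$. So $(T^j\omega,T^j\omega')$ is an admissible pair in $K$. Split both words after the $j$-th letter. Then
\[
f:=f_j^{T^j\omega}=\varphi\circ\wedge^2w^-,\qquad y^{T^j\omega}_{n-j}=w^+e,\qquad y^{T^j\omega'}_{n-j}=w'^+e.
\]
By Proposition \ref{Prop-order}, we have $h>(r/2)^\kappa$ on more than half of $B(\theta,r/2)$. By \eqref{approx} and \eqref{ends}, outside a set of volume $3e^{-c_0\beta n}$, the lines of $f,v^+,v'^+$ are within $e^{-c_0\beta n}+e^{-\chi\beta n+o(n)}$ of the three limit lines which define $h$. In view of \eqref{choice}, there is a point $z\in B(\theta,r/2)$ at which
\[
|f(v^+\wedge v'^+)|\geq\tfrac12(r/2)^\kappa\,|f|\,|v^+|\,|v'^+|.
\]
Now $\varphi(u\wedge u')=e^{-S_w-S_{w'}}f(v^+\wedge v'^+)$, and $-2n\lambda_1+j(\lambda_1+\lambda_2)+2(n-j)\lambda_1=-\chi j$. Hence, at this point,
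\begin{align}\label{lower}
|u\wedge u'|\geq r^\kappa e^{-\chi j-o(n)}.
\end{align}

On the other hand, the two words share their first and last $\lceil\beta n\rceil$ letters. By \eqref{ends} and its transpose, after changing the signs of $u'$ and $v'$ if necessary, we have $|u-u'|+|v-v'|\leq e^{-\chi\beta n+o(n)}$ at $z$. By \eqref{angle}, the quadratic term in Lemma \ref{Lem-linear} can then be absorbed into the left-hand side. Using \eqref{gradient} and Cauchy's inequality, we get
\[
|u\wedge u'|\leq Ce^{\sqrt n}\|E\|\leq Ce^{\sqrt n}\,r^{-1}\sup_{B(\theta,r)}|S_w-S_{w'}|.
\]
Together with \eqref{lower} and the inequality $(\kappa+1)\ee<\beta$, this proves \eqref{separation}. By transposition, \eqref{separation} also holds when $j$ is the length of the longest common suffix.

To prove (2), consider the words $w'$ with a given label whose functions $S_{w'}$ are within $\rho$ of $S_w$ on $B(\theta,r)$. If there is at most one such word, their total probability is at most $e^{-Hn+o(n)}$, by \eqref{regular}. Otherwise, by \eqref{separation}, they all share a prefix and a suffix of length at least
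\[
\ell=\frac{-\log(2\rho)-\beta n}{\chi}.
\]
These do not overlap, since the words are distinct. By \eqref{regular}, the total probability is then at most $e^{-2H\ell+o(n)}$. Summing over the labels and using \eqref{choice} gives (2). \qed

\section{Evaluation of polynomials at a typical point}\label{Sec-smooth}

\subsection{Decoupling}

We use the theorem of Bourgain, Demeter and Guth in the following form.

\begin{theorem}[\cite{BDG}]\label{Thm-BDG}
Let $1\leq j\leq D$, $p\geq j(j+1)$, $A\geq1$ and $\ee>0$. There is $C$ with the following property. Let $Q$ be a power of $2$ and let $F_1,\ldots,F_Q$ be Schwartz functions on $\bb R^{D+1}$. Assume that, for each $(\xi_0,\ldots,\xi_D)$ in the support of $\widehat F_l$, the point $(\xi_1,\ldots,\xi_j)$ is within $AQ^{-j}$ of the arc $\{(\sigma,\ldots,\sigma^j):\frac{l-1}Q\leq\sigma\leq\frac lQ\}$. Then
\[
\Big\|\sum_lF_l\Big\|_p^p\leq C\,Q^{p-1-\frac{j(j+1)}2+\ee}\sum_l\|F_l\|_p^p.
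\]
\end{theorem}

For functions on $\bb R^j$ and $p=j(j+1)$, this follows by H\"older's inequality from the $\ell^2$ decoupling inequality, as formulated in \cite[Theorem 1.2 and Section 3]{GLYZ}. Larger $p$ are obtained by the usual interpolation with the trivial bound for $p=\infty$, and the additional variables are handled by Fubini's theorem.

\subsection{A smoothing estimate}

Fix a real even Schwartz function $\psi$ on $\bb R$ whose Fourier transform is $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Set $\psi_\delta(x)=\delta^{-1}\psi(x/\delta)$. We identify polynomials with their vectors of coefficients. If $m$ is a measure on a space of polynomials, $m_x$ denotes its image under $P\mapsto P(x)$.

\begin{proposition}\label{Prop-smooth}
Let $q,D\geq1$, $\alpha\in(0,1)$ and $A\geq1$. There exist $\beta\in(0,1)$ and $c,C>0$ with the following property. Let $\delta\in(0,1)$, and let $m$ be a measure of mass at most $1$ on the real polynomials in $q$ variables of degree at most $D$ and norm at most $A$. Assume that every ball of radius $\delta$ has mass at most $A\delta^{1+\alpha}$. Then, for any $\delta'\in[\delta,\delta^{1-\beta}]$,
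\[
\int_{[-1,1]^q}\|m_x*(\psi_\delta-\psi_{\delta'})\|_1\,dx\leq C\delta^c.
\]
\end{proposition}

\begin{proof}
We first reduce to polynomials in one variable $\tau\in[0,1]$. Set
\[
\Gamma(\tau)=\big(\tau,\tau^{D+1},\ldots,\tau^{(D+1)^{q-1}}\big).
\]
Substituting $\Gamma$ sends distinct monomials of degree at most $D$ to distinct monomials. So, uniformly in $x\in[-2,1]^q$, the linear map $P\mapsto P(x+\Gamma(\cdot))$ is bi-Lipschitz onto its image, and the image of $m$ satisfies the assumptions with other values of $A$ and $D$. For each $\tau\in[0,1]$, the cube $[-2,1]^q+\Gamma(\tau)$ contains $[-1,1]^q$. Hence the result follows by integrating the one variable estimate over $x$.

In one variable, $P(\tau)=\langle P,\gamma(\tau)\rangle$, where $\gamma(\tau)=(1,\tau,\ldots,\tau^D)$. Let $p=D(D+1)$ and $\beta=\alpha/(2D)$, and let $N$ be a multiple of $D!$ with $D/N\leq\alpha/(10p)$. We may assume that $\delta$ is small. A smooth partition of unity in the logarithm of the frequency writes $\psi_\delta-\psi_{\delta'}$ as a sum of $O(\delta^{-D/N}\log(1/\delta))$ functions $\phi$, such that $\|\phi\|_1\leq C$ and $\widehat\phi$ is supported in one of the two intervals $\pm[R,(1+\delta^{D/N})R]$, for some $R\in[\frac14\delta^{\beta-1},\delta^{-1}]$. It suffices to prove, for each of them, that
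\begin{align}\label{piece}
\int_0^1\|m_\tau*\phi\|_1\,d\tau\leq C\delta^{\alpha/(3p)}.
\end{align}

By duality, there is a measurable function $b$ with $|b|\leq1$ such that the left-hand side of \eqref{piece} equals $\int F\,dm$, where
\[
F(P)=\int_0^1G(\tau,P(\tau))\,d\tau,\qquad G(\tau,x)=\int_{\bb R}b(\tau,y)\phi(y-x)\,dy.
\]
We have $|G|\leq C$. After a complex conjugation if necessary, the spectrum of $G(\tau,\cdot)$ lies in $[R,(1+\delta^{D/N})R]$. Choose a Schwartz function $\Phi$ on $\bb R^{D+1}$ with spectrum in the unit ball and with $|\Phi|\geq1$ on the ball of radius $A$. For an interval $I\subset[0,1]$, set
\[
F_I(P)=\Phi(P)\int_IG(\tau,P(\tau))\,d\tau.
\]
Let $Q$ be the power of $2$ with $Q^N\leq R<(2Q)^N$. Then $\delta^{D/N}\leq Q^{-D}$, so the points of the spectrum of $F_I$ have the form
\begin{align}\label{spectrum}
R\big(\mu\gamma(\tau)+O(Q^{-N})\big),\qquad\tau\in I,\quad1\leq\mu\leq1+Q^{-D}.
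\end{align}

Let $1\leq i\leq N$, let $I=[\tau_0,\tau_0+Q^{1-i}]$ and put $j=j_i=\min\{D,\lfloor N/i\rfloor\}$. There is a linear automorphism of $\bb R^{D+1}$ which sends $\gamma(\tau)$ to $\gamma(\sigma)$, where $\sigma=Q^{i-1}(\tau-\tau_0)$. Its $l$-th coordinate has norm $O(Q^{(i-1)l})$. Apply it to \eqref{spectrum} and divide by $R$. For $1\leq l\leq j$, the $l$-th coordinate becomes
\[
\mu\sigma^l+O(Q^{(i-1)j-N})=\sigma^l+O(Q^{-j}),
\]
because $ij\leq N$. So Theorem \ref{Thm-BDG} applies after this change of variables. It gives
\[
\|F_I\|_p^p\leq CQ^{p-1-\frac{j_i(j_i+1)}2+\ee}\sum_{I'}\|F_{I'}\|_p^p,
\]
where $I'$ runs over the $Q$ equal parts of $I$. We use this for $i=1,\ldots,N$ in turn. Observe that
\[
\sum_{i=1}^N\frac{j_i(j_i+1)}2=\sum_{j=1}^Dj\cdot\#\{i:j_i\geq j\}=DN.
\]
Each of the $Q^N$ final intervals satisfies $\|F_I\|_p\leq CQ^{-N}$. Therefore
\[
\|\Phi F\|_p^p\leq CQ^{N(p-1)-DN+N\ee}\,Q^{N-Np}\leq CR^{-D+\ee}.
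\]

Finally, the spectrum of $\Phi F$ lies in a ball of radius $C/\delta$. Hence $\Phi F=(\Phi F)*\Psi_\delta$, where $\Psi_\delta=\delta^{-D-1}\Psi(\cdot/\delta)$ for a fixed even Schwartz function $\Psi$, and so $|\Phi F|^p\leq C|\Phi F|^p*|\Psi_\delta|$. The assumption on $m$ gives $m*|\Psi_\delta|\leq C\delta^{\alpha-D}$. Taking $\ee=\alpha/6$, we obtain
\[
\int|F|^p\,dm\leq C\delta^{\alpha-D}R^{-D+\ee}\leq C\delta^{\alpha-\beta D-\ee}=C\delta^{\alpha/3}.
\]
Now \eqref{piece} follows from H\"older's inequality.
\end{proof}

\section{Local limit theorems at exponentially small scales}\label{Sec-proof}

Let $\nu_n=\nu_n^\theta$ be the law of $\log\|g_n\cdots g_1\|-n\lambda_1$. For $\sigma>0$, we write
\[
\nu_{n,\sigma}=\nu_n*\psi_{ne^{-\sigma n}}.
\]
We first show that $\nu_{n,\sigma}$ is close to $G_n$ for small $\sigma$, and then that it hardly depends on $\sigma\in(0,H)$.

\subsection{The larger scales}

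\begin{lemma}\label{Lem-coarse}
Let $\theta\in\Theta^*$. For any small enough $\sigma>0$, we have
\[
\sqrt n\,\|\nu_{n,\sigma}-G_n\|_\infty\xrightarrow[n\to\infty]{}0\qquad\text{and}\qquad\|\nu_{n,\sigma}-G_n\|_1\xrightarrow[n\to\infty]{}0.
\]
\end{lemma}

\begin{proof}
Split a random word into its halves $w^-$ and $w^+$, and let $x$ be a first left singular unit vector of $w^+(\theta)$. By (P3), outside an event of probability $Ce^{-cn}$, the ratio of the second singular value of $w^+(\theta)$ to the first is at most $e^{-\chi n/3}$, and $\|w^-(\theta)\|\leq e^{\chi n/6}|w^-(\theta)x|$. In that case,
\[
S_w(\theta)=S_{w^+}(\theta)+\log|w^-(\theta)x|+O(e^{-\chi n/6}).
\]
Conditioning on $w^+$ and using (P5), we get
\[
|\widehat\nu_n(t)|\leq C(1+|t|)^Ce^{-cn\min\{t^2,1\}},\qquad t\in\bb R.
\]
The Fourier transform of $\nu_{n,\sigma}$ is supported in $|t|\leq e^{\sigma n}$. If $\sigma$ is small, its $L^1$ norm on $|t|\geq1$ is therefore exponentially small. On $|t|\leq1$, we rescale by $\sqrt n$ and use the central limit theorem and dominated convergence. This gives $\sqrt n\,\|\widehat\nu_{n,\sigma}-\widehat G_n\|_1\to0$, which implies the first assertion.

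The second one follows from the first on $[-R\sqrt n,R\sqrt n]$. Outside this interval, the integral of $|\nu_{n,\sigma}|$ is at most $\|\psi\|_1\,\nu_n\{|x|>(R-1)\sqrt n\}+o(1)$, which is small for large $R$ by (P3).
\end{proof}

\subsection{The smaller scales}

\begin{proposition}\label{Prop-fine}
Let $0<\sigma_0<\sigma_1<H$. For almost every $\theta\in\Theta$ satisfying \eqref{gap}, we have
\[
\|\nu_{n,\sigma_1}-\nu_{n,\sigma_0}\|_1=O(1/n).
\]
\end{proposition}

\begin{proof}
It suffices to work in a bounded open set $O\subset\bb R^q$ which is the range of a real analytic chart of $\Theta$. Consider rational numbers $\alpha,\ee\in(0,1)$ and integers $D,A\geq1$, and put $r=e^{-\ee n}$. We call $\theta\in O$ \emph{$n$-good} for these parameters if $\theta+[-r,r]^q\subset O$ and if there are a set $W$ of words of length $n$, a real number $L$, and real polynomials $(P_w)_{w\in W}$ of degree at most $D$ and norm at most $A$, such that:
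\begin{itemize}
\item[(i)] $\bb P(W^c)\leq A/n$;
\item[(ii)] $|S_w(\theta+rx)-L-nP_w(x)|\leq e^{-Hn}$ for $w\in W$ and $x\in[-1,1]^q$;
\item[(iii)] for $e^{-\sigma_1n}\leq\delta\leq e^{-\sigma_0n}$, the image $m$ of $\bb P|_W$ under $w\mapsto P_w$ gives mass at most $\delta^{1+\alpha}$ to every ball of radius $\delta$.
\end{itemize}

We first check that every $\theta\in\Theta^*\cap O$ satisfying \eqref{gap} is $n$-good for all large $n$, for some choice of the parameters. By \eqref{gap}, we can choose $\alpha$ with
\[
1+2\alpha<\min\{2H/\chi,H/\sigma_1\}.
\]
Apply Proposition \ref{Prop-sep} with $\eta=\alpha\sigma_0/2$ to obtain $\ee$ and $W=W_n$, and take $D>4H/\ee$ and $L=n\lambda_1$. The function $x\mapsto(S_w(\theta+rx)-L)/n$ is holomorphic and bounded by $1$ for $|x|<r^{-1/2}$. Let $P_w$ be its Taylor polynomial of degree $D$. By Cauchy's inequalities, $P_w$ has bounded norm, and the remainder is $O(r^{D/2})=O(e^{-2Hn})$ for complex $|x|\leq\sqrt q$. This gives (i) and (ii), if $A$ is large. If $P_w$ and $P_{w'}$ lie in a common ball of radius $\delta$, then $|S_w-S_{w'}|\leq Cn\delta$ on $B(\theta,r)$. So the mass of this ball is at most
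\[
e^{\eta n}\max\big\{(Cn\delta)^{2H/\chi},e^{-Hn}\big\}\leq(Cn)^{2H/\chi}e^{\eta n}\delta^{1+2\alpha}\leq\delta^{1+\alpha}
\]
for large $n$, which is (iii).

Now fix the parameters, and let $\theta$ be any $n$-good point. The constants below do not depend on $\theta$. One passes from $e^{-\sigma_1n}$ to $e^{-\sigma_0n}$ in a bounded number of steps $\delta\mapsto\delta'$ allowed by Proposition \ref{Prop-smooth}. By that proposition and Markov's inequality,
\[
\|m_x*(\psi_{e^{-\sigma_1n}}-\psi_{e^{-\sigma_0n}})\|_1\leq e^{-cn}
\]
for all $x\in[-1,1]^q$ outside a set of measure $Ce^{-cn}$. This norm is unchanged if we translate the measure, or if we dilate both the measure and the kernels by $n$. After the dilation, moving every atom by at most $e^{-Hn}$ changes it by $O(e^{-(H-\sigma_1)n})$. Adding the words outside $W$ changes it by at most $2A\|\psi\|_1/n$. So, by (i) and (ii),
\begin{align}\label{fine}
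\|\nu^{\theta'}_{n,\sigma_1}-\nu^{\theta'}_{n,\sigma_0}\|_1\leq C/n
\end{align}
for all $\theta'\in\theta+[-r,r]^q$ outside a set of measure $Ce^{-cn}r^q$.

A maximal $r$-separated set of $n$-good points has $O(r^{-q})$ elements, and the corresponding cubes cover all $n$-good points. Hence the $n$-good points $\theta'$ at which \eqref{fine} fails are contained in a set of measure $O(e^{-cn})$. By the Borel--Cantelli lemma, almost every point which is $n$-good for all large $n$ satisfies \eqref{fine} for all large $n$. Since there are countably many choices of the parameters, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

Let $\theta\in\Theta^*$ satisfy \eqref{gap} and the conclusion of Proposition \ref{Prop-fine} for all rational $\sigma_0,\sigma_1$. Given $s<H$, choose a rational $\sigma_1\in(s,H)$, and a rational $\sigma_0<\sigma_1$ to which Lemma \ref{Lem-coarse} applies.

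We have $F_{n,\delta_n}=\nu_n*V_n$, where $V_n=\delta_n^{-1}\mathbf 1_{[-\delta_n,0]}$. As $\delta_n\geq e^{-sn}$,
\[
\|V_n-V_n*\psi_{ne^{-\sigma_1n}}\|_1\leq Cne^{-(\sigma_1-s)n}.
\]
Together with Proposition \ref{Prop-fine}, this gives
\[
\|F_{n,\delta_n}-\nu_{n,\sigma_0}*V_n\|_1=O(1/n).
\]
By Lemma \ref{Lem-coarse}, and because $\delta_n\leq1$, the difference $\nu_{n,\sigma_0}*V_n-G_n$ tends to $0$ in $L^1$ and is uniformly $o(n^{-1/2})$. This proves \eqref{global}. It also proves \eqref{local}, since $\upsilon\sqrt{2\pi n}\,G_n\to1$ uniformly on $[a,b]$.

Finally, let $\theta\in\Theta^*$ be arbitrary, let $H<s'<s$ and let $\delta_n\leq e^{-sn}$. There are at most $e^{s'n}$ words of probability at least $e^{-s'n}$. Their contribution to $F_{n,\delta_n}$ is supported on a set of measure at most $e^{-(s-s')n}$. By Hoeffding's inequality, the remaining words have total probability at most $e^{-cn}$, and this bounds the integral of their contribution. By Markov's inequality, $\sqrt n\,F_{n,\delta_n}$ tends to $0$ in measure. \qed

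\end{document}
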